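\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Qp}{\overline{Q}{}'}
\begin{document}
\title{A fully nonlinear equation on CR three-manifolds with positive Webster curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the CR analogue of the theorem of Chang, Gursky and Yang on positive Ricci curvature. A closed embeddable CR three-manifold with positive Yamabe constant and positive total $Q'$-curvature has a contact form whose Webster curvature and torsion satisfy $R>2|A|$ everywhere. The constant $2$ is optimal. We also show that such a manifold is a connected sum of spherical space forms, and is a single space form if it bounds a domain in $\mathbb{C}^2$. Earlier topological results required a hypothesis on the covering spaces.
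\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed, connected, strictly pseudoconvex CR manifold of dimension three. A contact form $\theta$ with positive Levi form determines a volume form $dv=\theta\wedge d\theta$, a Webster curvature $R$, and a torsion $A$. We write $|A|=|A_{11}|$ in a unitary frame. With these conventions the standard sphere has $R=2$ and volume $4\pi^2$. The CR Yamabe constant is
\begin{align}
Y(M)=\inf_\theta\ Vol(\theta)^{-1/2}\int_M R\,dv .
\end{align}
A second invariant comes from the functional
\begin{align}
\mathcal{I}(\theta)=\int_M\big(R^2-4|A|^2\big)\,dv .
\end{align}
Case and Yang \cite{CY1} showed that
\begin{align}\label{Ichange}
\mathcal{I}(e^\sigma\theta)=\mathcal{I}(\theta)+3\int_M\big(\sigma P_\theta\sigma+2\sigma Q_\theta\big)\,dv,
\end{align}
where $P_\theta$ is the CR Paneitz operator and $Q_\theta$ is the CR $Q$-curvature. Suppose that $M$ is embeddable in some $\mathbb{C}^N$. Takeuchi \cite{Tak} proved that $P_\theta\geq0$, and that there is a contact form with $Q_\theta=0$. By (\ref{Ichange}), every such form minimizes $\mathcal{I}$. The minimum
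\begin{align}\label{Qdef}
\Qp(M)=\min_\theta\ \mathcal{I}(\theta)
\end{align}
is the \emph{total $Q'$-curvature}. Pseudo-Einstein forms have $Q_\theta=0$, so this agrees with the original definition in \cite{CY1}, \cite{Hir}. For the boundary of a domain in $\mathbb{C}^2$ it is $-16\pi^2$ times the Burns--Epstein invariant \cite{BE}.

The main theorem turns an inequality between these two invariants into a pointwise one.

\begin{theorem}\label{main}
Let $M$ be embeddable with $Y(M)>0$, and let $0<c\leq2$. If
\begin{align}\label{assump}
\Qp(M)+\Big(\frac{4}{c^2}-1\Big)Y(M)^2>0,
\end{align}
then $M$ has a smooth contact form with $R>c|A|$ at every point.
\end{theorem}

The case of most interest is the endpoint.

\begin{corollary}\label{CRCGY}
If $M$ is embeddable, $Y(M)>0$ and $\Qp(M)>0$, then $M$ has a smooth contact form with $R>2|A|$.
\end{corollary}

The condition $R>2|A|$ plays the part of positive Ricci curvature in dimension three. For instance, it is the curvature hypothesis in the CR Lichnerowicz estimate \cite{Chiu}. The Riemannian model for Corollary \ref{CRCGY} is the theorem of Chang, Gursky and Yang \cite{CGY}: on a four-manifold, positivity of the Yamabe constant and of the total $Q$-curvature yields a conformal metric of positive Ricci curvature. The analogy between total $Q$-curvature and total $Q'$-curvature is the theme of \cite{CY1}, but to our knowledge the CR counterpart of this deformation theorem has remained open. We will see that the corollary fails if $\Qp>0$ is weakened to $\Qp\geq0$, and also if $2$ is replaced by a larger number.

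The closest earlier result is topological, and comes from passing to covering spaces.

\begin{theorem}[Case--Yang \cite{CY2}]
If $M$ is universally embeddable, $Y(M)\geq0$ and $\Qp(M)>0$, then $M$ is contact diffeomorphic to a quotient of the standard sphere.
\end{theorem}

Universal embeddability is a condition on the covers of $M$. It is stronger than embeddability, and it fails for arbitrarily small embeddable deformations of the standard $\mathbb{RP}^3$. Our second result does without it.

\begin{theorem}\label{top}
Let $M$ be embeddable with $Y(M)>0$ and $\Qp(M)>0$.

(i) $M$ is diffeomorphic to a connected sum of spherical space forms. In particular $b_1(M)=0$.

(ii) If $M$ bounds a bounded strictly pseudoconvex domain $\Omega\subset\mathbb{C}^2$, then $M$ is diffeomorphic to a spherical space form. If in addition $\Omega$ is simply connected, it is diffeomorphic to a ball.
\end{theorem}

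This is not a full extension of the Case--Yang theorem. We do not exclude nontrivial connected sums in (i), and we do not identify the contact structure.

To prove Theorem \ref{main}, fix a contact form $\theta$ with $R>0$. Let $T$ be its Reeb field, $\nabla$ the horizontal gradient, and $\Delta_b$ the sublaplacian. For $\hat\theta=e^{-u}\theta$ one has \cite{Lee}
\begin{align}\label{hat}
\hat R=e^uR_u,\qquad |\hat A|=e^u|A_u|,\qquad d\hat v=e^{-2u}dv,
\end{align}
where
\begin{align}\label{change}
R_u=R+2\Delta_bu-|\nabla u|^2,\qquad A_u=A_{11}-iu_{11}-i(u_1)^2 .
\end{align}
We study the equations
\begin{align}\label{path}
R_u+\epsilon T^2u-t\sqrt{|A_u|^2+\epsilon}=R\,e^{u},\qquad 0\leq t\leq c,\quad 0<\epsilon\leq1 .
\end{align}
The plan is that of Gursky and Viaclovsky \cite{GV}, who reproved and extended the theorem of \cite{CGY}. The path starts at a scalar curvature equation. The sign of the exponent on the right makes the linearization invertible and bounds $u$ from above. An invariant integral, together with a Harnack inequality, then bounds $u$ from below.

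The new difficulty is that for $\epsilon=0$ the equation is only subelliptic, and the regularity theory used in \cite{GV} is unavailable. (See \cite{LM} for CR invariant equations of this kind on the Heisenberg group, and \cite{DM} for estimates under a Cordes condition.) Two observations let us avoid that theory. First, a cancellation special to (\ref{change}) gives a Lipschitz bound independent of $\epsilon$. Second, averaging a solution along the Reeb flow for time $\epsilon^{3/4}$ removes the term $\epsilon T^2u$ at negligible cost.

Section \ref{ell} describes the structure of (\ref{path}). Sections \ref{C0} and \ref{C1} contain the uniform estimates, and Section \ref{exist} finishes the proof of Theorem \ref{main}. Theorem \ref{top} is proved in Section \ref{topsec} by a separate, semilinear argument. Section \ref{ex} gives the examples showing sharpness.

\section{Ellipticity}\label{ell}

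Let $X_1$, $X_2=JX_1$ be a local frame of the contact distribution, orthonormal for $d\theta(\cdot,J\cdot)$. The structure equations are
\begin{align}\label{struct}
[X_1,X_2]=\gamma_1X_1+\gamma_2X_2-T,\qquad [T,X_i]=\omega JX_i-\tau X_i ,
\end{align}
where $\gamma_1,\gamma_2,\omega$ are functions and $\tau$ is symmetric with eigenvalues $\pm|A|$. In these terms
\begin{align}\label{Rframe}
\begin{split}
R&=X_1\gamma_2-X_2\gamma_1-\gamma_1^2-\gamma_2^2-\omega,\\
\Delta_b&=X_1^2+X_2^2-\gamma_2X_1+\gamma_1X_2 .
\end{split}
\end{align}
Put $p_i=X_iu$ and $H_{ij}=X_iX_ju$. The matrix $H$ is not symmetric; by (\ref{struct}),
\begin{align}\label{Tu}
|Tu|\leq2|H|+C|p| .
\end{align}
Use the unitary frame $(X_1-iX_2)/\sqrt2$ in (\ref{change}), and write $iA_u=B_1-iB_2$. Then
\begin{align}\label{local}
\begin{split}
R_u&=2(H_{11}+H_{22})-|p|^2+\ell_0,\\
B_1&=\tfrac12(H_{11}-H_{22})+\tfrac12(p_1^2-p_2^2)+\ell_1,\\
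B_2&=\tfrac12(H_{12}+H_{21})+p_1p_2+\ell_2,
\end{split}
\end{align}
where each $\ell_j(x,p)$ is affine in $p$ with smooth coefficients. Rotating the frame through a constant angle rotates $B=(B_1,B_2)$ through twice that angle. We work with finitely many local frames and their constant rotations. Unless stated otherwise, constants depend on $(M,\theta)$ and $c$, but not on $u$, $t$ or $\epsilon$.

\begin{lemma}\label{structure}
Let $0\leq t\leq2$, and let $\zeta\in\mathbb{R}^2$ satisfy $|\zeta|\leq1$. Then
\begin{align}\label{Gzeta}
R_u-t\,\zeta\cdot B=a^{ij}H_{ij}+N(p,p)-|p|^2+\ell_0-t\zeta_1\ell_1-t\zeta_2\ell_2,
\end{align}
where
\begin{align*}
N=-\frac t2\begin{pmatrix}\zeta_1&\zeta_2\\ \zeta_2&-\zeta_1\end{pmatrix},\qquad a=2I+N,\qquad I\leq a\leq3I .
\end{align*}
Moreover, at each point of $M$ the quantity $R_u-t|A_u|$ is a concave function of $u$.
\end{lemma}
\begin{proof}
The formula follows from (\ref{local}). The eigenvalues of $N$ are $\pm t|\zeta|/2$, which lie in $[-1,1]$. This gives the bounds on $a$, and shows that the quadratic form $N(p,p)-|p|^2$ is negative semidefinite. Thus (\ref{Gzeta}) is concave in $(p,H)$, and so is its minimum over $\zeta$, which is $R_u-t|A_u|$.
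\end{proof}

\begin{proposition}\label{invert}
Equation (\ref{path}) is elliptic. Its linearization at a solution is an isomorphism $C^{2,\alpha}(M)\to C^{\alpha}(M)$.
\end{proposition}
\begin{proof}
The linearization is $\mathcal{L}-Re^u$, where
\begin{align}\label{L}
\mathcal{L}=a^{ij}X_iX_j+\epsilon T^2+b^jX_j,\qquad b=2Np-2p+O(1),
\end{align}
and $a$, $N$ are as in Lemma \ref{structure} with $\zeta=B/\sqrt{|B|^2+\epsilon}$. The operator $\mathcal{L}$ is elliptic and $Re^u>0$. The maximum principle and Schauder theory \cite{GT} give the conclusion.
\end{proof}

The equation depends smoothly on its arguments, so $C^{2,\alpha}$ solutions are smooth.

\section{$C^0$ estimate}\label{C0}

\begin{proposition}\label{upper}
Every solution of (\ref{path}) satisfies $u\leq0$.
\end{proposition}
\begin{proof}
At a maximum of $u$ we have $\nabla u=0$, $\Delta_bu\leq0$ and $T^2u\leq0$. At that point $Re^u\leq R_u+\epsilon T^2u\leq R$.
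\end{proof}

The lower bound is the only place where embeddability and (\ref{assump}) are used.

\begin{proposition}\label{lower}
Assume the hypotheses of Theorem \ref{main}. For each $C_1$ there are $\epsilon_0>0$ and $C_0$ with the following property. If $\epsilon\leq\epsilon_0$, and $u$ solves (\ref{path}) with $|\nabla u|+|Tu|\leq C_1$, then $u\geq-C_0$.
\end{proposition}
\begin{proof}
Write $Y=Y(M)$. Since $Y>0$, the Cauchy--Schwarz inequality gives $\int\hat R^2d\hat v\geq Y^2$ for every contact form. By (\ref{hat}) and (\ref{Qdef}),
\begin{align}\label{below}
\begin{split}
\int_M\big(R_u^2-t^2|A_u|^2\big)dv
&=\frac{t^2}4\,\mathcal{I}(e^{-u}\theta)+\Big(1-\frac{t^2}4\Big)\int_M\hat R^2d\hat v\\
&\geq\frac{t^2}4\,\Qp(M)+\Big(1-\frac{t^2}4\Big)Y^2 .
\end{split}
\end{align}
The last expression is affine in $t^2$. It is positive at $t=0$, and by (\ref{assump}) also at $t=c$. It is therefore at least some $\lambda>0$ on $[0,c]$.

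Put $\rho=R_u+\epsilon T^2u$. The equation shows that $\rho>0$, and squaring it gives
\begin{align*}
\rho^2-t^2|A_u|^2=t^2\epsilon+2\rho Re^u-R^2e^{2u}\leq4\epsilon+2\rho Re^u .
\end{align*}
The Reeb flow preserves $dv$, so $\int\rho\,dv=\int(R-|\nabla u|^2)\,dv\leq\int R\,dv$. Hence
\begin{align}\label{above}
\int_M\big(\rho^2-t^2|A_u|^2\big)dv\leq C\epsilon+Ce^{\max u}.
\end{align}

To compare (\ref{below}) with (\ref{above}) we need a lower bound for $\int R_uT^2u\,dv$. By (\ref{struct}), any two functions satisfy
\begin{align*}
T\langle\nabla f,\nabla h\rangle=\langle\nabla Tf,\nabla h\rangle+\langle\nabla f,\nabla Th\rangle+O(|\nabla f||\nabla h|).
\end{align*}
Take $f=u$, $h=Tu$, and integrate. With constants now depending on $C_1$, we find
\begin{align*}
\int_M\Delta_bu\,T^2u\,dv=-\int_M\langle\nabla u,\nabla T^2u\rangle\,dv\geq\int_M\big(|\nabla Tu|^2-C|\nabla Tu|\big)dv .
\end{align*}
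Integration by parts along $T$ also gives
\begin{align*}
\int_M(R-|\nabla u|^2)\,T^2u\,dv&=-\int_MT(R-|\nabla u|^2)\,Tu\,dv\\
&\geq-C\int_M(1+|\nabla Tu|)\,dv .
\end{align*}
Together these show that $\int R_uT^2u\,dv\geq-C$. Consequently $\int\rho^2dv\geq\int R_u^2\,dv-C\epsilon$, and
\begin{align*}
\lambda\leq C\epsilon+Ce^{\max u}.
\end{align*}
For small $\epsilon$ this bounds $\max u$ from below. The oscillation of $u$ is bounded in terms of $C_1$, so the proof is complete.
\end{proof}

\section{Harnack inequality}\label{C1}

\begin{proposition}\label{grad}
There is a constant $C_1$, independent of $t$ and $\epsilon$, such that every solution of (\ref{path}) satisfies $|\nabla u|+|Tu|\leq C_1$.
\end{proposition}

We apply the maximum principle to $|\nabla u|^2+\nu(Tu)^2$, a quantity familiar from linear subelliptic theory \cite{BG}. Commuting derivatives produces a term of size $|\nabla u|^2|Tu|$. It has the same homogeneity as the good terms, so it must be computed exactly.

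\begin{proof}
Let $\nu>0$ be a small constant, to be chosen. Let $x_0$ be a maximum point of $|p|^2+\nu(Tu)^2$, and put $K=1+|p|$. Rotate the frame so that $B_2(x_0)=0$. All computations below are made at $x_0$. There $N=\mathrm{diag}(\kappa,-\kappa)$ with $|\kappa|\leq1$, and (\ref{local}), (\ref{L}) give
\begin{align}\label{key}
p_1p_2=-\tfrac12(H_{12}+H_{21})+O(K),\qquad p_2b^1-p_1b^2=4\kappa p_1p_2+O(K).
\end{align}
Apply $V\in\{X_1,X_2,T\}$ to the equation. Its left side depends explicitly on $x$ only through the $\ell_j$, so
\begin{align}\label{diff}
a^{ij}VX_iX_ju+\epsilon VT^2u+b^jVX_ju=V(Re^u)+O(K).
\end{align}

First take $V=X_k$. By (\ref{struct}),
\begin{align*}
X_iX_jX_ku-X_kX_iX_ju&=O(|\nabla Tu|+|H|+K),\\
T^2X_ku-X_kT^2u&=O(|\nabla Tu|+K).
\end{align*}
Since $u\leq0$, we also have $X_k(Re^u)=O(K)$. Therefore
\begin{align*}
\mathcal{L}p_k=b^j(H_{jk}-H_{kj})+O(|\nabla Tu|+|H|+K).
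\end{align*}
Using (\ref{key}), we compute
\begin{align*}
\sum_{j,k}p_kb^j(H_{jk}-H_{kj})&=(p_2b^1-p_1b^2)(H_{12}-H_{21})\\
&=-2\kappa(H_{12}^2-H_{21}^2)+O(K|H|).
\end{align*}
On the other hand,
\begin{align*}
\sum_ka^{ij}H_{ik}H_{jk}=(2+\kappa)(H_{11}^2+H_{12}^2)+(2-\kappa)(H_{21}^2+H_{22}^2).
\end{align*}
So the commutator merely interchanges the coefficients of $H_{12}^2$ and $H_{21}^2$. As $2\pm\kappa\geq1$, it follows that
\begin{align}\label{Lp}
\tfrac12\mathcal{L}|p|^2\geq|H|^2-CK(|\nabla Tu|+|H|+K).
\end{align}

Next take $V=T$ in (\ref{diff}). The brackets $[T,X_i]$ are horizontal and $|b|\leq CK$. With (\ref{Tu}) this gives $\mathcal{L}(Tu)=O(|H|+K^2)$, and hence
\begin{align}\label{LT}
\tfrac12\mathcal{L}(Tu)^2\geq|\nabla Tu|^2+\epsilon(T^2u)^2-C(|H|^2+|H|K^2+K^3).
\end{align}

At $x_0$ we have $\mathcal{L}\big(|p|^2+\nu(Tu)^2\big)\leq0$. Insert (\ref{Lp}) and (\ref{LT}), and apply Young's inequality to the terms $K|\nabla Tu|$, $K|H|$ and $\nu|H|K^2$. For all sufficiently small $\nu\leq\frac14$ we obtain
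\begin{align}\label{almost}
\tfrac12|H|^2+\nu\epsilon(T^2u)^2\leq C_2\nu^2K^4+C(\nu)K^3,
\end{align}
with $C_2$ independent of $\nu$.

Finally, the equation implies $R_u+\epsilon T^2u>0$, so $|p|^2\leq4|H|+\epsilon|T^2u|+CK$. Since $\epsilon\leq1$, this gives
\begin{align*}
K^4\leq C_3\big(|H|^2+\epsilon(T^2u)^2+1\big).
\end{align*}
Fix $\nu$ so small that also $2C_2C_3\nu\leq1$. Then (\ref{almost}) yields
\begin{align*}
\tfrac14|H|^2+\frac{\nu}{2C_3}K^4\leq CK^3 .
\end{align*}
Thus $K$ and $|H|$ are bounded at $x_0$, and by (\ref{Tu}) so is $Tu$. This bounds the maximum of $|p|^2+\nu(Tu)^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{exist}

The second derivatives are allowed to grow as $\epsilon\to0$, provided the rate is controlled.

\begin{proposition}\label{C2}
There is $\alpha\in(0,1)$ such that, for each fixed $\epsilon$, the functions $u-\max u$, with $u$ a solution of (\ref{path}), are bounded in $C^{2,\alpha}(M)$ uniformly in $t$. Moreover,
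\begin{align}\label{Hbound}
|X_iX_ju|\leq C\epsilon^{-1/2}
\end{align}
with $C$ independent of $t$ and $\epsilon$.
\end{proposition}
\begin{proof}
We use Safonov's form \cite{Saf} of the Evans--Krylov estimate. Suppose that $v$ is smooth on a closed ball and satisfies
\begin{align}\label{Bellman}
\inf_\zeta\big\{\mathcal{A}_\zeta^{kl}(z)D_{kl}v+f_\zeta(z)\big\}=0,
\end{align}
where the $\mathcal{A}_\zeta$ are uniformly elliptic and uniformly Lipschitz. Then, for some $\alpha>0$ and in the interior weighted norms of \cite{GT},
\begin{align}\label{Saf}
|v|^*_{2,\alpha}\leq C\big(|v|_0+\sup_\zeta|f_\zeta|^{(2)}_{0,\alpha}\big).
\end{align}

Let $x_0\in M$ and $r=\sqrt\epsilon$. By a linear change of a chart from a fixed finite atlas, choose coordinates $y$ centred at $x_0$ in which $X_1,X_2,T$ agree with $\partial_1,\partial_2,\partial_3$ at the origin. Substitute $y=(rz_1,rz_2,r^2z_3)$, and put
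\begin{align*}
E_1=rX_1,\qquad E_2=rX_2,\qquad E_3=r^2T,\qquad v=\frac{u-u(x_0)}r .
\end{align*}
The $\partial_3$-components of $X_1$ and $X_2$ vanish at $y=0$. Hence the coefficients of the $E_k$ in the $z$ coordinates are bounded in every $C^m$, uniformly in $r$. At $z=0$ the $E_k$ are the coordinate fields, so they form a uniformly nondegenerate frame on a ball of fixed radius. For $i,j\leq2$,
\begin{align*}
E_iv=p_i,\qquad E_3v=rTu,\qquad E_iE_jv=rH_{ij},\qquad E_3^2v=r\epsilon T^2u .
\end{align*}
By Proposition \ref{grad}, $|v|+|Dv|\leq C$ on this ball.

Multiply (\ref{path}) by $r$, and use Lemma \ref{structure} together with
\begin{align*}
\sqrt{|B|^2+\epsilon}=\max_{|\zeta|\leq1}\Big\{\zeta\cdot B+\sqrt{\epsilon(1-|\zeta|^2)}\Big\}.
\end{align*}
The equation takes the form (\ref{Bellman}), with the principal part of $a^{ij}E_iE_j+E_3^2$. Each $f_\zeta$ is the sum of $-rRe^u$ and a polynomial of degree at most two in $Dv$, whose coefficients are bounded in $C^1$. Since $Dv$ is bounded and $u\leq0$,
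\begin{align*}
|f_\zeta|^{(2)}_{0,\alpha}\leq C(1+|v|^*_{1,\alpha}).
\end{align*}
Interpolation absorbs this term into the left side of (\ref{Saf}). So $|v|^*_{2,\alpha}\leq C$, and both assertions follow.
\end{proof}

Fix $\epsilon\leq\epsilon_0$, with $\epsilon_0$ given by Propositions \ref{lower} and \ref{grad}. Consider the set of $t\in[0,c]$ for which (\ref{path}) has a smooth solution. It contains $0$, where $u=0$ is a solution. It is open by Proposition \ref{invert}, and closed by Propositions \ref{upper}, \ref{lower}, \ref{grad} and \ref{C2}. Hence there is a solution $u$ at $t=c$.

Write $G[u]=R_u-c|A_u|$. Since $u\geq-C_0$, this solution satisfies
\begin{align}\label{Gu}
G[u]\geq\delta-\epsilon T^2u,\qquad \delta=e^{-C_0}\min R>0,
\end{align}
and $\delta$ does not depend on $\epsilon$. It remains to get rid of the last term.

Let $\varphi_s$ be the flow of $T$, and put $u_s=u\circ\varphi_s$. The flow preserves the contact distribution. For small $s$, therefore, $(\varphi_s)_*X_i-X_i$ is a horizontal field whose $C^1$ norm is $O(|s|)$. Proposition \ref{grad} and (\ref{Hbound}) give
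\begin{align*}
X_iu_s&=(X_iu)\circ\varphi_s+O(|s|),\\
X_iX_ju_s&=(X_iX_ju)\circ\varphi_s+O(|s|\epsilon^{-1/2}).
\end{align*}
By (\ref{local}), $G$ is a Lipschitz function of $(x,p,H)$ as long as $p$ is bounded. So (\ref{Gu}) implies
\begin{align*}
G[u_s]\geq G[u]\circ\varphi_s-C|s|\epsilon^{-1/2}\geq\delta-\epsilon\,\partial_s^2u_s-C|s|\epsilon^{-1/2}.
\end{align*}
Now set
\begin{align*}
\bar u=\frac1{s_0}\int_0^{s_0}u_s\,ds,\qquad s_0=\epsilon^{3/4}.
\end{align*}
The function $G$ is concave by Lemma \ref{structure}, and $|\partial_su_s|\leq C_1$. Hence
\begin{align*}
G[\bar u]\geq\frac1{s_0}\int_0^{s_0}G[u_s]\,ds\geq\delta-\frac{2C_1\epsilon}{s_0}-Cs_0\epsilon^{-1/2}\geq\delta-C\epsilon^{1/4}.
\end{align*}
This is positive for small $\epsilon$. By (\ref{hat}), the smooth contact form $e^{-\bar u}\theta$ satisfies $R>c|A|$. \qed

\section{Proof of Theorem \ref{top}}\label{topsec}

On an embeddable $M$, the constant $Y(M)$ is attained by a smooth contact form of constant Webster curvature, and $Y(M)\leq4\pi$; see \cite{JL}, \cite{CMY}, \cite{Tak}. For that form, (\ref{Qdef}) says
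\begin{align}\label{Yam}
\Qp(M)+4\int_M|A|^2dv\leq Y(M)^2\leq16\pi^2\qquad\text{when }Y(M)>0 .
\end{align}
Under the assumptions of Theorem \ref{top}, the following proposition therefore applies.

\begin{proposition}\label{PSC}
If $M$ has a contact form with $R>0$ and $4\int|A|^2dv<Y(M)^2$, then $M$ carries a Riemannian metric of positive scalar curvature.
\end{proposition}

We use metrics adapted to $\theta$, as Chern and Hamilton did \cite{CH}, but we let the length of the Reeb field vary. This leads to an inequality resembling the Lichnerowicz equation of relativity, for which integral solvability conditions were found in \cite{HPP}.

\begin{proof}
\emph{Step 1: the metric.} Given a smooth $w>0$, declare $e_1=X_1$, $e_2=X_2$, $e_3=T/w$ to be orthonormal. Put $l_i=X_i\log w$. By (\ref{struct}),
\begin{align*}
[e_1,e_2]=\gamma_1e_1+\gamma_2e_2-we_3,\qquad [e_3,e_i]=w^{-1}(\omega J-\tau)e_i+l_ie_3 .
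\end{align*}
For an orthonormal frame with $[e_a,e_b]=C_{ab}^de_d$ and $m_a=C_{ab}^b$, the scalar curvature is
\begin{align*}
S=2e_a(m_a)-m_am_a-\tfrac12C_{ab}^dC_{ad}^b-\tfrac14C_{ab}^dC_{ab}^d .
\end{align*}
Here $m=(\gamma_2-l_1,-\gamma_1-l_2,0)$, and the last two terms add up to
\begin{align*}
-\gamma_1^2-\gamma_2^2-l_1^2-l_2^2-2\omega-\tfrac12w^2-2|A|^2w^{-2}.
\end{align*}
Comparing with (\ref{Rframe}), we find
\begin{align*}
S=2R-\frac{2\Delta_bw}{w}-\frac{w^2}2-\frac{2|A|^2}{w^2}.
\end{align*}
Define
\begin{align*}
\mathcal{N}(w)=R-\frac{3\Delta_bw}w-\frac{|\nabla w|^2}{w^2}.
\end{align*}
The Riemannian volume form is $w\,dv$. For $\psi=\sqrt w\,\chi$, an integration by parts gives
\begin{align*}
\int_M\big(8|\nabla\psi|^2+S\psi^2\big)w\,dv
=\int_M\Big[8|\nabla\chi|^2+2\Big(\mathcal{N}(w)-\frac{w^2}4-\frac{|A|^2}{w^2}\Big)\chi^2\Big]w^2dv .
\end{align*}
The full gradient is at least as long as the horizontal one. So the Riemannian conformal Laplacian is positive, and the proposition follows, once we find $w$ with
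\begin{align}\label{goal}
\mathcal{N}(w)>\frac{w^2}4+\frac{|A|^2}{w^2}.
\end{align}

\emph{Step 2: an iteration.} Write $Y=Y(M)$. Choose $\eta>0$ so that $h=|A|^2+\eta$ satisfies $\int h\,dv\leq Y^2/4$. The definition of $Y$ says that $\int(4|\nabla f|^2+Rf^2)\,dv\geq Y\|f\|_4^2$. Since $R>0$, it follows that
\begin{align}\label{Sob}
\int_M\big(2|\nabla f|^2+Rf^2\big)dv\geq\frac Y2\|f\|_4^2 .
\end{align}
Starting from $w_0=0$, we construct smooth functions $w_{k+1}>0$ with
\begin{align}\label{iter}
\mathcal{N}(w_{k+1})=\frac{w_k^2}4+\frac h{w_{k+1}^2},\qquad \|w_{k+1}\|_4^2\leq Y .
\end{align}
In terms of $z=w_{k+1}^{4/3}$, the equation reads
\begin{align}\label{zeq}
\Big(-\frac94\Delta_b+R-\frac{w_k^2}4\Big)z=hz^{-1/2}.
\end{align}
If $\|w_k\|_4^2\leq Y$, the operator on the left is positive by (\ref{Sob}) and H\"older's inequality. Small and large multiples of its first eigenfunction are then a subsolution and a supersolution. So (\ref{zeq}) has a positive solution, which is smooth by subelliptic regularity \cite{FS}.

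Let $w=w_{k+1}$. For both $\beta=1$ and $\beta=2$, integration by parts gives
\begin{align*}
\int_M\mathcal{N}(w)w^{2\beta}dv=\int_M\big(2|\nabla w^\beta|^2+Rw^{2\beta}\big)dv .
\end{align*}
Combining this with the equation, (\ref{Sob}) and $\|w_k\|_4^2\leq Y$, we get
\begin{align*}
\frac Y4\|w^\beta\|_4^2\leq\int_Mh\,w^{2\beta-2}dv .
\end{align*}
For $\beta=1$ this is the bound required in (\ref{iter}), so the induction continues. For $\beta=2$ it bounds $w_{k+1}$ in $L^8$, uniformly in $k$.

\emph{Step 3: convergence.} The sequence is nondecreasing. Indeed, suppose $w_k\geq w_{k-1}$. At a minimum of $w_{k+1}/w_k$ we have $\mathcal{N}(w_{k+1})\leq\mathcal{N}(w_k)$, and (\ref{iter}) forces $w_{k+1}\geq w_k$ at that point, hence everywhere.

In particular $w_k\geq w_1>0$ for $k\geq1$. By (\ref{zeq}) and the $L^8$ bound, the functions $w_k^{4/3}$ and their sublaplacians are bounded in $L^{12/5}$. The exponent $12/5$ exceeds half the homogeneous dimension $4$, so the Folland--Stein estimates \cite{FS} bound these functions in a H\"older space. Thus $w_k$ converges uniformly. For large $k$ and $w=w_{k+1}$,
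\begin{align*}
\mathcal{N}(w)-\frac{w^2}4-\frac{|A|^2}{w^2}=\frac\eta{w^2}-\frac{w_{k+1}^2-w_k^2}4>0,
\end{align*}
which is (\ref{goal}).
\end{proof}

By Perelman's classification \cite{Per}, $M$ is now a connected sum of spherical space forms and copies of $S^1\times S^2$. To go further we use the following known facts.

\begin{itemize}
\item[(a)] An embeddable $M$ bounds a compact complex surface $X$ with strictly pseudoconvex boundary \cite{HL}. Conversely, the boundary of any connected surface of this kind is connected and embeddable.
\item[(b)] Such an $X$ is diffeomorphic to a blow-up of a Stein domain \cite{BO}.
\item[(c)] An embedded two-sphere in the boundary of a Stein domain of complex dimension two bounds a properly embedded three-ball. A Stein domain with boundary $S^3$ is diffeomorphic to a ball. See \cite{El} and \cite[Chapter 16]{CE}.
\end{itemize}

The next lemma is the covering argument of \cite{CY2}, applied only to those covers of $M$ that extend over $X$.

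\begin{lemma}\label{cover}
Every connected finite cover of $X$ has degree at most $16\pi^2/\Qp(M)$.
\end{lemma}
\begin{proof}
Let $k$ be the degree and $M'$ the boundary of the cover. By (a), $M'$ is connected and embeddable. Lifting a contact form with $R>0$ shows that $Y(M')>0$. Lifting one with $Q_\theta=0$ shows that $\Qp(M')=k\Qp(M)$. Now apply (\ref{Yam}) to $M'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
(i) Suppose $M$ has a summand $S^1\times S^2$. Then it contains a nonseparating sphere, which bounds a three-ball in $X$ by (b) and (c). This ball does not separate $X$. So $X$ has connected cyclic covers of every degree, contrary to Lemma \ref{cover}.

(ii) Take $X=\overline\Omega$, a Stein domain, so that $H_3(X)=0$. The Mayer--Vietoris sequence for $M\subset S^4$ shows that $H_j(X)$ is a direct summand of $H_j(M)$ for $j=1,2$. By (i), $H_1(X)$ is finite and $H_2(X)=0$.

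Consider a splitting $M=M_1\#M_2$. The splitting sphere bounds a three-ball in $X$, and this ball separates $X$ because $H_1(X)$ is finite. Thus $X$ is a boundary connected sum of compact domains $X_1,X_2\subset\mathbb{C}^2$ with $\partial X_j=M_j$ and $H_2(X_j)=H_3(X_j)=0$.

By Rokhlin's theorem, the Poincar\'e sphere bounds no domain in $\mathbb{C}^2$. It is therefore not a summand of $M$. Every other spherical space form except $S^3$ has nontrivial first homology. So if $M_j\neq S^3$, then $H_1(M_j)\neq0$. In that case $X_j$ is not a homology ball, and hence $H_1(X_j)\neq0$.

If neither $M_j$ were $S^3$, then $\pi_1(X)$ would map onto the free product $H_1(X_1)*H_1(X_2)$ of two nontrivial finite groups. This group is infinite and residually finite, which again contradicts Lemma \ref{cover}. So $M$ is a single space form.

Finally, if $\Omega$ is simply connected, then $X$ is a homology ball and $H_1(M)=0$. Hence $M=S^3$, and $X$ is a ball by (c).
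\end{proof}

\section{Examples}\label{ex}

The maximum principle gives a simple way to rule out pinched contact forms.

\begin{proposition}\label{obstruct}
Let $0<c\leq4$. If one contact form on $M$ has $R\leq c|A|$ everywhere, then no contact form has $R>c|A|$ everywhere.
\end{proposition}
\begin{proof}
Let $\theta$ be the first form, and let $e^{-u}\theta$ be any other. At a maximum of $u$ the gradient vanishes and the horizontal Hessian is nonpositive, so $|u_{11}|\leq-\frac12\Delta_bu$. At that point,
\begin{align*}
R_u-c|A_u|\leq R-c|A|+2\Delta_bu+c|u_{11}|\leq0 .
\end{align*}
\end{proof}

(1) \emph{The inequality $\Qp>0$ must be strict.} Regard the Heisenberg group as the boundary of the Siegel domain $\{\operatorname{Im}w>|z|^2\}$, with its flat contact form $\theta_0$. Remove the origin and divide by the dilation $(z,w)\mapsto(2z,4w)$. The quotient is $S^1\times S^2$. It bounds the corresponding quotient of the domain, so it is embeddable.

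The function $u=\log|w|$ is CR pluriharmonic, and $e^{-u}\theta_0$ descends to a pseudo-Einstein form on the quotient. In the unitary frame $\partial_z+i\bar z\,\partial_{\operatorname{Re}w}$,
\begin{align*}
u_1=\frac{i\bar z}w,\qquad u_{11}=\frac{2\bar z^2}{w^2},\qquad \Delta_bu=|\nabla u|^2=\frac{2|z|^2}{|w|^2}.
\end{align*}
Therefore $R_u=2|A_u|=2|z|^2/|w|^2$, and so $Y>0$ and $\Qp=0$. Theorem \ref{main} gives a contact form with $R>c|A|$ for every $c<2$. Proposition \ref{obstruct} shows that there is none for $c=2$.

(2) \emph{The constant $2$ is optimal.} For $s>1$, consider the left-invariant structure on $SO(3)=\mathbb{RP}^3$ with
\begin{align*}
[X_1,X_2]=-T,\qquad [T,X_1]=-s^2X_2,\qquad [T,X_2]=s^{-2}X_1 .
\end{align*}
These are the level sets of $|z|^2$ on the quadric $z_1^2+z_2^2+z_3^2=1$, so they are embeddable. Their double covers are the non-embeddable spheres of Rossi \cite{Ros}. By (\ref{struct}) and (\ref{Rframe}),
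\begin{align*}
R=\tfrac12(s^2+s^{-2}),\qquad |A|=\tfrac12(s^2-s^{-2}).
\end{align*}
The $Q$-curvature is constant and has integral zero, so it vanishes. Thus $\Qp>0$ exactly when $s^4<3$. As $s^4$ increases to $3$, the ratio $R/|A|$ decreases to $2$. By Proposition \ref{obstruct}, Corollary \ref{CRCGY} is false with any larger constant.

(3) \emph{The Yamabe constant alone does not suffice in Theorem \ref{top}.} The three-torus $\{|\operatorname{Im}z|=1\}\subset\mathbb{C}^2/\mathbb{Z}^2$ is embeddable. It has a frame with $[X_1,X_2]=-T$, $[T,X_1]=-X_2$ and $[T,X_2]=0$. Hence $R=|A|=\frac12$ and $Y>0$, although the torus admits no metric of positive scalar curvature.

\end{document}
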